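\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\corank}{corank}

\title{Multicolor Ramsey numbers beyond the first-moment barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r(t;\ell)$ be the $\ell$-color Ramsey number of $K_t$. For fixed $\ell$, the best known lower bound is $2^{(\ell-1)t/2}$ up to lower-order factors, due to Erd\H{o}s for $\ell=2$ and to Brada\v{c} for $\ell\ge3$. This is also the limit of the first-moment argument behind those results. We show that it is not the true order of growth. We improve it exponentially for every $\ell\ge22$, and prove that $r(t;\ell)\ge 2^{17\ell t/32-O(\ell+t)}$.
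\end{abstract}

\section{Introduction}

The Ramsey number $r(t;\ell)$ is the least $N$ such that every $\ell$-coloring of the edges of $K_N$ contains a monochromatic $K_t$. We are interested in its exponential growth rate when $\ell$ is fixed and $t\to\infty$.

The Erd\H{o}s--Szekeres argument \cite{ES} gives $r(t;\ell)\le\ell^{\ell t}$. This was improved exponentially for every $\ell$ by Balister et al.\ \cite{Bal}, and Yang and Mao \cite{YM} obtain a saving of $\exp(-\Omega(t/\log^2\ell))$. In the other direction, Erd\H{o}s \cite{Erd} proved that $r(t;2)>2^{t/2}$. For more colors, the known lower bounds have the form $2^{c\ell t-O(t)}$, with the following values of $c$.

\begin{center}
\begin{tabular}{ll}
Products of random colorings (Abbott \cite{Abb}, Lefmann \cite{Lef}) & $0.264\ldots$\\
Conlon and Ferber \cite{CF} & $7/24=0.291\ldots$\\
Wigderson \cite{Wig} & $3/8$\\
Sawin \cite{Saw} & $0.383\ldots$\\
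Campos and Pohoata \cite{CP}; Attwa, Vidal and Morris \cite{AVM} & slightly larger, below $0.4$\\
Brada\v{c} \cite{Bra} & $1/2$
\end{tabular}
\end{center}

More precisely, Brada\v{c} proved that $r(t;\ell)=\Omega(2^{(\ell-1)t/2})$, which extends the bound of Erd\H{o}s to any number of colors. (In the opposite regime, with $t$ fixed and $\ell\to\infty$, a construction of OpenAI gives growth superexponential in $\ell$; see \cite{Odd}. We do not consider that regime.)

The value $2^{(\ell-1)t/2}$ is a natural barrier. Suppose that the vertices receive independent uniform labels $(a,b)$, where $a$ and $b$ are binary vectors. Suppose also that $\ell-1$ colors are defined by bilinear forms in the labels, and that the last color goes to the pairs on which all the forms vanish. Once the $a$'s are fixed, each vanishing condition is a homogeneous linear equation in the $b$'s. Hence a given $t$-set is a clique in the last color with probability at least $2^{-(\ell-1)\binom t2}$, whichever forms are used. The union bound over $t$-sets therefore fails beyond $2^{(\ell-1)t/2+o(t)}$ vertices, just as it does for a random $2$-coloring when $\ell=2$. We pass this barrier.

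\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $t\ge3$ and $\ell\ge6$,
\[
r(t;\ell)\ \ge\ 2^{\alpha_\ell t-C\ell},
\qquad\text{where}\qquad
\alpha_\ell=\frac{\ell-1}{2}+\frac18\left\lfloor\frac{\ell-18}{4}\right\rfloor=\frac{17}{32}\,\ell-O(1).
\]
In particular, for every fixed $\ell\ge22$, the number $r(t;\ell)$ is exponentially larger than $2^{(\ell-1)t/2}$.
\end{theorem}

The theorem gives nothing new for $\ell\le21$. It also leaves open whether $\log r(t;\ell)$ is $O(\ell t)$ for $t$ large in terms of $\ell$.

\paragraph{The idea.}
Our vertices are not sampled independently. The vertex set is a product $X\times Y$ but, unlike in the classical product coloring \cite{Abb,Lef}, the same colors are used on both factors. These colors come in groups of four. Each color in a group is defined by a linear order and a low-rank matrix $P_i(x,x')+M_i(y,y')$ over $\F$, and we impose the relation
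\[
M_1+M_2+M_3+M_4=0.
\]

On pairs with $x\neq x'$ the four orders agree. If such a pair receives none of the four colors, then adding the four equations eliminates $y$ and $y'$. The union bound for these leftover pairs thus runs over subsets of $X$ alone, and does not involve $|Y|$.

Inside a fiber $\{x\}\times Y$, the relation would make one of the four colors useless. So inside the fibers we reverse two of the four orders, after which the relation no longer applies. Our main estimate, Proposition~\ref{prop:inner}, shows that for suitable matrices $M_i$ the fibers can then be essentially as large as linear algebra permits. Each group of four colors contributes a factor $2^{3t/8}$ to $|X|$ and a factor $2^{7t/4}$ to $|Y|$. The product is $2^{17t/8}$, compared with $2^{2t}$ for four colors in \cite{Bra}.

Scalar products over finite fields were brought to this problem by Conlon and Ferber \cite{CF}. Overlaying independent copies of a construction goes back to Alon and R\"odl \cite{AR} and Wigderson \cite{Wig}. The ordered rank argument in Lemma~\ref{lem:rank} is due to Brada\v{c} \cite{Bra}, and Proposition~\ref{prop:outer} is a variant of the count underlying his bound. The two-level coloring and Proposition~\ref{prop:inner} are new. All proofs are self-contained.

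\paragraph{Conventions.}
All vector spaces and matrices are over $\F$, and $\ip{\cdot}{\cdot}$ is the standard scalar product. A square matrix is \emph{hollow} if its diagonal is zero. All constants in $O(\cdot)$ are absolute. Since $\prod_{i\ge1}(1-2^{-i})>1/4$, the following standard facts hold for $0\le k\le n$. The number of $k$-dimensional subspaces of $\F^n$ lies between $2^{k(n-k)}$ and $4\cdot2^{k(n-k)}$. At least a quarter of all $n\times k$ matrices have rank $k$.

\section{The coloring}

Let $S$ be a square matrix indexed by a finite set, and let $\prec$ be a linear order on that set. Define the graph $G(S,\prec)$ by joining $v\prec w$ whenever $S(v,w)=1$.

\begin{lemma}\label{lem:rank}
If $S$ is hollow and has rank at most $t-2$, then $G(S,\prec)$ is $K_t$-free for every linear order $\prec$.
\end{lemma}

\begin{proof}
Suppose that $v_1\prec\dots\prec v_t$ is a clique. The matrix $(1+S(v_i,v_j))_{i,j\le t}$ has ones on the diagonal and zeros above it, so it has rank $t$. But it is the sum of a matrix of rank $1$ and a matrix of rank at most $t-2$, a contradiction.
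\end{proof}

The next two propositions supply the matrices on $X$ and on $Y$. They are proved in Sections~\ref{sec:outer} and~\ref{sec:inner}.

\begin{proposition}\label{prop:outer}
Let $q\in\{1,4\}$ and $e\ge0$, and suppose that $n=qe\le t$. For every $N$ there is a random $q$-tuple of hollow $N\times N$ matrices $P_1,\dots,P_q$, each of rank at most $e$, such that for every $t$-set $T\subseteq[N]$,
\[
\Prob\Big(\sum_{i=1}^qP_i(u,v)=0\text{ for all }u<v\text{ in }T\Big)\le 2^{-nt+n^2/2+O(t)}.
\]
\end{proposition}

\begin{proposition}\label{prop:inner}
Let $1\le d\le t$. For every $N$ there is a random quadruple of hollow $N\times N$ matrices $M_1,\dots,M_4$, each of rank at most $d$, which always satisfy
\[
M_1+M_2+M_3+M_4=0,
\]
and such that for every $t$-set $T\subseteq[N]$,
\[
\Prob\big(M_1(u,v)=M_2(u,v)=M_3(v,u)=M_4(v,u)=0\text{ for all }u<v\text{ in }T\big)\le 2^{-2dt+O(t)}.
\]
\end{proposition}

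\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\ell=4m+h+2$ with $0\le h\le3$, and put
\[
e=\lfloor t/8\rfloor,\qquad d=t-2-e.
\]
We use the union bound in the following form. If each $t$-subset of $[N]$ is bad with probability at most $p\le1$, and $N=\lfloor p^{-1/t}\rfloor$, then $\binom Ntp<1$. So in some outcome no $t$-set is bad, and $N\ge\frac12p^{-1/t}$.

\medskip\noindent\emph{The outer factor.}
On an ordered set $X$, take $m$ quadruples $(P_{g,1},\dots,P_{g,4})$, $g\in[m]$, from Proposition~\ref{prop:outer} with $q=4$ and rank bound $e$. Take also $h$ matrices $Q_j$, $j\in[h]$, from the same proposition with $q=1$ and rank bound $t-2$. Make these $m+h$ choices independently. Call a $t$-subset of $X$ \emph{bad} if all its pairs $x<x'$ satisfy
\begin{equation}\label{eq:badX}
\sum_{i=1}^4P_{g,i}(x,x')=0\quad(g\in[m]),\qquad Q_j(x,x')=0\quad(j\in[h]).
\end{equation}
Since $4e=t/2-O(1)$, a given $t$-set is bad with probability at most $2^{-(3m/8+h/2)t^2+O(\ell t)}$. We may therefore fix $X$ and these matrices so that no $t$-set is bad and
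\[
|X|\ge2^{(3m/8+h/2)t-O(\ell)}.
\]

\medskip\noindent\emph{The inner factor.}
On an ordered set $Y$, take $m$ independent quadruples $(M_{g,1},\dots,M_{g,4})$ from Proposition~\ref{prop:inner}. Call a $t$-subset of $Y$ \emph{bad} if all its pairs $y<y'$ satisfy
\begin{equation}\label{eq:badY}
M_{g,1}(y,y')=M_{g,2}(y,y')=M_{g,3}(y',y)=M_{g,4}(y',y)=0\qquad(g\in[m]).
\end{equation}
Since $2d=7t/4-O(1)$, we may fix $Y$ and these matrices so that no $t$-set is bad and
\[
|Y|\ge2^{7mt/4-O(\ell)}.
\]

\medskip\noindent\emph{The colors.}
Define two linear orders $\prec_+$ and $\prec_-$ on $X\times Y$. In both, $(x,y)$ precedes $(x',y')$ whenever $x<x'$. On each fiber $\{x\}\times Y$, the order $\prec_+$ follows the order of $Y$, while $\prec_-$ follows its reverse. For $v=(x,y)$ and $w=(x',y')$, set
\[
S_{g,i}(v,w)=P_{g,i}(x,x')+M_{g,i}(y,y'),\qquad R_j(v,w)=Q_j(x,x').
\]
All these matrices are hollow and have rank at most $t-2$. By Lemma~\ref{lem:rank}, the $4m+h$ graphs
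\[
G(S_{g,1},\prec_+),\quad G(S_{g,2},\prec_+),\quad G(S_{g,3},\prec_-),\quad G(S_{g,4},\prec_-),\quad G(R_j,\prec_+)
\]
are $K_t$-free. Assign one color to each of them. A pair which is an edge of at least one of these graphs receives the color of any graph containing it. Each remaining pair $\{(x,y),(x',y')\}$ is colored \emph{black} if $x\ne x'$ and \emph{white} if $x=x'$. This uses $\ell$ colors, and it remains to check the last two.

Let $v=(x,y)$ and $w=(x',y')$ form a black pair with $x<x'$. Then $v$ precedes $w$ in both orders, so $S_{g,i}(v,w)=0$ and $R_j(v,w)=0$ for all $g,i,j$. As $\sum_iM_{g,i}=0$, we have
\[
\sum_{i=1}^4P_{g,i}(x,x')=\sum_{i=1}^4S_{g,i}(v,w)=0,
\]
so \eqref{eq:badX} holds. The vertices of a black $K_t$ would have distinct first coordinates, and these would form a bad subset of $X$. Hence there is no black $K_t$.

Let $v=(x,y)$ and $w=(x,y')$ form a white pair with $y<y'$. Then $v\prec_+w$ and $w\prec_-v$. Since $P_{g,i}(x,x)=0$, we obtain \eqref{eq:badY}. A white $K_t$ would lie in a single fiber and give a bad subset of $Y$. Hence there is no white $K_t$.

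It follows that $r(t;\ell)>|X||Y|\ge2^{(17m/8+h/2)t-O(\ell)}$. Finally,
\[
\frac{17m}{8}+\frac h2=\frac{\ell-1}{2}+\frac{m-4}{8}=\alpha_\ell.\qedhere
\]
\end{proof}

\section{The outer matrices}\label{sec:outer}

Let $a=(a_1,\dots,a_t)$ be a sequence of vectors. An index $u$ is a \emph{forward pivot} of $a$ if $a_u\notin\spn(a_1,\dots,a_{u-1})$. It is a \emph{backward pivot} if $a_u\notin\spn(a_{u+1},\dots,a_t)$. A sequence of rank $k$ has exactly $k$ pivots of each kind.

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Independently for each $u\in[N]$ and $i\in[q]$, choose $(a_u^i,b_u^i)\in\F^e\times\F^e$ uniformly subject to $\ip{a_u^i}{b_u^i}=0$. Put $P_i(u,v)=\ip{a_u^i}{b_v^i}$. These matrices are hollow and have rank at most $e$. Moreover, $\sum_iP_i(u,v)=\ip{a_u}{b_v}$, where $a_u,b_v\in\F^n$ are the concatenated vectors.

We may assume that $T=[t]$. Each condition $\ip{a_u^i}{b_u^i}=0$ holds for at least half of all pairs. So, at the cost of a factor $2^{4t}$, we may take all the $a_u$ and $b_u$ to be independent and uniform in $\F^n$.

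Fix a set $I\subseteq[t]$ of size $k\le n$. We bound the probability that $I$ is the set of forward pivots of $a$ and that $\ip{a_u}{b_v}=0$ for all $u<v$. Expose the pairs $(a_v,b_v)$ in order, and let $\rho_v=|I\cap[v-1]|$. If no requirement has failed before step $v$, then $a_1,\dots,a_{v-1}$ span a space of dimension $\rho_v$. The vector $b_v$ is orthogonal to this space with probability $2^{-\rho_v}$. If $v\notin I$, then $a_v$ must also lie in this space, which has probability $2^{\rho_v-n}$. The probability in question is therefore at most
\[
2^{-n(t-k)-\binom k2}=2^{-nt+n^2/2-(n-k)^2/2+k/2}\le2^{-nt+n^2/2+t}.
\]
Summing over the at most $2^t$ sets $I$ completes the proof.
\end{proof}

\section{The inner matrices}\label{sec:inner}

Fix $1\le d\le t$ and let $V=\F^{2d}$. A \emph{random projection} is a linear map $\Pi\colon V\to V$ chosen uniformly among those of rank $d$ with $\Pi^2=\Pi$. These maps form one orbit under conjugation by $\mathrm{GL}(V)$.

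Let $\Pi$ and $\Pi'$ be independent random projections. Given these, choose independently for each $u\in[N]$ a pair $(a_u,b_u)\in V\times V$, uniformly subject to
\begin{equation}\label{eq:diag}
\ip{a_u}{b_u}=\ip{\Pi a_u}{b_u}=\ip{\Pi'a_u}{b_u}=0.
\end{equation}
Define
\begin{align*}
M_1(u,v)&=\ip{\Pi a_u}{b_v}, & M_2(u,v)&=\ip{(\mathrm{Id}-\Pi)a_u}{b_v},\\
M_3(u,v)&=\ip{\Pi'a_u}{b_v}, & M_4(u,v)&=\ip{(\mathrm{Id}-\Pi')a_u}{b_v}.
\end{align*}
These matrices are hollow and have rank at most $d$. Both $M_1+M_2$ and $M_3+M_4$ equal $(\ip{a_u}{b_v})_{u,v}$, so the four matrices sum to zero.

We may assume that $T=[t]$. Together with \eqref{eq:diag}, the event in Proposition~\ref{prop:inner} implies the three events
\begin{align*}
\mathcal Z&:\quad\ip{a_u}{b_v}=0\text{ for all }u,v\in[t],\\
\mathcal E&:\quad\ip{\Pi a_u}{b_v}=0\text{ for all }1\le u<v\le t,\\
\mathcal E'&:\quad\ip{\Pi'a_u}{b_v}=0\text{ for all }1\le v<u\le t.
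\end{align*}
For any $\Pi$, $\Pi'$ and $a_u$, at least $1/8$ of all vectors $b_u$ satisfy \eqref{eq:diag}. Dropping the conditioning on \eqref{eq:diag} therefore costs a factor of at most $8^t$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\Prob(\mathcal Z\cap\mathcal E\cap\mathcal E')\le2^{-2dt+O(t)}
\end{equation}
when $a_1,\dots,a_t,b_1,\dots,b_t$ are uniform in $V$, and are independent of each other and of $\Pi,\Pi'$.

We will classify the sequences $a=(a_u)$ and $b=(b_u)$ by their pivots. Sequences with unusual pivots may satisfy $\mathcal E$ and $\mathcal E'$ more easily, but they are also rarer, and the two effects will cancel.

\subsection{Entries of a random projection}

For integers $k,k'\ge0$, let
\[
\Delta(k,k')=\{(r,s)\in[k]\times[k']:r+s\le d\}.
\]

\begin{lemma}\label{lem:projection}
Let $x_1,\dots,x_k$ and $y_1,\dots,y_{k'}$ be two linearly independent sequences in $V$, with $\ip{x_r}{y_s}=0$ for all $r,s$. Then for any prescribed values $w_{rs}\in\F$,
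\[
\Prob\big(\ip{\Pi x_r}{y_s}=w_{rs}\text{ for all }(r,s)\in\Delta(k,k')\big)\le2^{-|\Delta(k,k')|+O(d)}.
\]
\end{lemma}

\begin{proof}
Vectors with index greater than $d$ play no role, so assume that $k,k'\le d$. The space orthogonal to all the $y_s$ has dimension at least $d$. Extend the $x_r$ to a basis of a $d$-dimensional subspace $U$ of that space, and then extend the $y_s$ to a basis of $U^\perp$. The bound for the extended sequences implies the original bound, by summing over the values of the additional entries. We may thus assume that $k=k'=d$. Write $\Delta=\Delta(d,d)$, and let $A$ be the $d\times d$ matrix $(\ip{\Pi x_r}{y_s})_{r,s}$.

\medskip\noindent\emph{The distribution of $A$.}
The matrix $A$ represents the map $U\to V/U$ induced by $\Pi$. Every pair of automorphisms of $U$ and of $V/U$ is induced by an element of $\mathrm{GL}(V)$, and the distribution of $\Pi$ is invariant under conjugation. Hence all matrices of a given rank are equally likely to occur as $A$.

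The kernel of the induced map is
\[
\{x\in U:\Pi x\in U\}=(U\cap\im\Pi)\oplus(U\cap\ker\Pi).
\]
To estimate its dimension we may, by symmetry, fix $\Pi$ and choose $U$ uniformly. For given $c_1+c_2=c$, the number of pairs of subspaces $U_1\subseteq\im\Pi$ and $U_2\subseteq\ker\Pi$ of dimensions $c_1$ and $c_2$ is at most
\[
16\cdot2^{c_1(d-c_1)+c_2(d-c_2)}\le16\cdot2^{cd-c^2/2}.
\]
For $c\le d$, a fixed $c$-dimensional subspace lies in $U$ with probability $\prod_{i=0}^{c-1}\frac{2^d-2^i}{2^{2d}-2^i}\le2^{-cd}$. It follows that
\[
\Prob(\corank A=c)\le16(d+1)2^{-c^2/2}.
\]
There are at least $\frac14 2^{c(d-c)+d(d-c)}=\frac14 2^{d^2-c^2}$ matrices of corank $c$. So every $d\times d$ matrix $W$ satisfies
\begin{equation}\label{eq:point}
\Prob(A=W)\le64(d+1)\,2^{-d^2+(\corank W)^2/2}.
\end{equation}

\medskip\noindent\emph{Summing over completions.}
Now let $W$ be uniformly random among the $2^{d^2-|\Delta|}$ matrices with the prescribed entries on $\Delta$. Its rows are independent, and row $r$ has exactly $r$ free entries. If $W$ has corank $c$, then exactly $c$ of its rows lie in the span of the rows preceding them. Fix their positions $r_1<\dots<r_c$ and expose the rows in order. If the rows before $r_j$ follow this pattern, they span a space of dimension $r_j-j$. Row $r_j$ is uniform on a set of size $2^{r_j}$, so it lies in that space with probability at most $2^{-j}$. Thus
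\[
\Prob(\corank W=c)\le\binom dc2^{-c^2/2},\qquad\text{and so}\qquad\Ex\,2^{(\corank W)^2/2}\le2^d.
\]
Summing \eqref{eq:point} over all completions now gives the bound $64(d+1)2^{d-|\Delta|}$.
\end{proof}

\subsection{Pivots and defects}

Let $a=(a_1,\dots,a_t)$ have rank $k$, forward pivots $i_1<\dots<i_k$ and backward pivots $j_1>\dots>j_k$. Its \emph{defects} are
\[
\delta^+(a)=\sum_{r=1}^k(i_r-r),\qquad\delta^-(a)=\sum_{r=1}^k(t+1-r-j_r).
\]
Every term in these sums is nonnegative.

\begin{lemma}\label{lem:conditional}
Fix sequences $a,b\in V^t$ of ranks $k,k'$ which satisfy $\mathcal Z$. Then
\begin{align*}
\Prob(\mathcal E\mid a,b)&\le2^{-|\Delta(k,k')|+\delta^+(a)+\delta^-(b)+O(t)},\\
\Prob(\mathcal E'\mid a,b)&\le2^{-|\Delta(k,k')|+\delta^-(a)+\delta^+(b)+O(t)}.
\end{align*}
\end{lemma}

\begin{proof}
The second bound follows from the first by reversing both sequences. For the first, let $i_1<\dots<i_k$ be the forward pivots of $a$, and let $j_1>\dots>j_{k'}$ be the backward pivots of $b$. The vectors $x_r=a_{i_r}$ and $y_s=b_{j_s}$ satisfy the hypotheses of Lemma~\ref{lem:projection}.

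Call $(r,s)\in\Delta(k,k')$ \emph{exceptional} if $i_r\ge j_s$. We claim that there are at most $\delta^+(a)+\delta^-(b)$ exceptional pairs. Since $r+s\le d\le t$, we have $r<t+1-s$. An exceptional pair therefore satisfies either
\[
r<t+1-s\le i_r\qquad\text{or}\qquad j_s\le i_r<t+1-s.
\]
For each $r$, at most $i_r-r$ values of $s$ satisfy the first condition. For each $s$, at most $t+1-s-j_s$ values of $r$ satisfy the second, because the $i_r$ are distinct. This proves the claim.

The event $\mathcal E$ forces $\ip{\Pi x_r}{y_s}=0$ for every non-exceptional pair in $\Delta(k,k')$. Apply Lemma~\ref{lem:projection} and sum over all values of the exceptional entries.
\end{proof}

The \emph{row space} of $a\in V^t$ is the subspace $\{(\varphi(a_1),\dots,\varphi(a_t)):\varphi\in V^*\}$ of $\F^t$. For a nonzero vector in $\F^t$, call the positions of its first and last nonzero entries its \emph{start} and its \emph{end}. The forward pivots of $a$ are exactly the starts of nonzero vectors in its row space, and the backward pivots are exactly the ends. The next proof uses minimal-span bases, a standard tool in coding theory \cite{KS}.

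\begin{lemma}\label{lem:subspaces}
Let $I,J\subseteq[t]$ have size $k$, and put $L=\sum_{j\in J}j-\sum_{i\in I}i$. The number of $k$-dimensional subspaces of $\F^t$ with set of starts $I$ and set of ends $J$ is at most $2^{L+k}$.
\end{lemma}

\begin{proof}
Define the \emph{length} of a nonzero vector to be its end minus its start. In a subspace of the given kind, choose a basis of minimum total length. If two basis vectors had the same start, then replacing a longer one by their sum would reduce the total length. The same holds for ends. So the starts of the basis vectors are the $k$ elements of $I$, their ends are the $k$ elements of $J$, and their total length is $L$.

List the basis as $w_1,\dots,w_k$ in increasing order of start. Its \emph{pattern} is the permutation $\pi$ of $[k]$ such that $w_r$ ends at the $\pi(r)$-th smallest element of $J$. The pattern determines the start and end of each $w_r$. Hence at most $2^L$ lists of vectors have a given pattern.

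If $r<s$ and $\pi(r)>\pi(s)$, then $w_s$ starts after and ends before $w_r$. We may add to each $w_r$ any linear combination of such vectors $w_s$, and the result is another basis with the same pattern. So a subspace with one basis of pattern $\pi$ has at least $2^{\inv(\pi)}$ of them, where $\inv(\pi)$ is the number of inversions. The number of subspaces is therefore at most
\[
2^L\sum_\pi2^{-\inv(\pi)}=2^L\prod_{r=1}^k\big(1+2^{-1}+\dots+2^{-(r-1)}\big)\le2^{L+k}.\qedhere
\]
\end{proof}

When $I$ and $J$ are the sets of forward and backward pivots of $a$, the definitions give
\begin{equation}\label{eq:L}
L=k(t-k)-\delta^+(a)-\delta^-(a).
\end{equation}

\subsection{Proof of \eqref{eq:goal}}

The \emph{type} of $(a,b)$ consists of the sets of forward and backward pivots of $a$ and of $b$. There are at most $2^{4t}$ types, so it suffices to bound the contribution of a single type $\tau$ which is compatible with $\mathcal Z$. The type determines the ranks $k,k'\le t$ of $a$ and $b$, as well as the total defect
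\[
\delta=\delta^+(a)+\delta^-(a)+\delta^+(b)+\delta^-(b).
\]
Put $n=k+k'$. The event $\mathcal Z$ forces $n\le2d$.

By Lemma~\ref{lem:subspaces} and \eqref{eq:L}, there are at most $2^{k(t-k)+k'(t-k')-\delta+2t}$ choices for the two row spaces. The row space of a sequence determines all linear relations among its terms. So the sequence is determined by its row space and its terms at the forward pivots. This leaves at most $2^{2dk}$ choices for $a$. Under $\mathcal Z$, the terms of $b$ lie in a space of dimension $2d-k$ determined by $a$, which leaves at most $2^{(2d-k)k'}$ choices for $b$. There are $2^{4dt}$ pairs $(a,b)$ in all, so
\begin{align*}
\log_2\Prob(\mathcal Z,\ \text{type }\tau)
&\le-4dt+k(t-k)+k'(t-k')+2dk+(2d-k)k'-\delta+2t\\
&=-2dt+(n-t)(2d-n)+kk'-\delta+2t.
\end{align*}
Given $a$ and $b$, the events $\mathcal E$ and $\mathcal E'$ are independent. When we multiply by the two bounds of Lemma~\ref{lem:conditional}, the defects cancel:
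\begin{equation}\label{eq:type}
\log_2\Prob(\mathcal Z\cap\mathcal E\cap\mathcal E',\ \text{type }\tau)\le-2dt+(n-t)(2d-n)+kk'-2|\Delta(k,k')|+O(t).
\end{equation}

Let $D$ be the area of the region $\{(\xi,\eta)\in[0,k]\times[0,k']:\xi+\eta\le d\}$. This region consists of $|\Delta(k,k')|$ unit squares and at most $d$ half-squares, so $|\Delta(k,k')|\ge D-d$. By \eqref{eq:type}, it remains to show that
\[
\Phi:=(n-t)(2d-n)+kk'-2D\le0.
\]
By symmetry we may assume that $k\le k'$. Then $k\le d$, and there are three cases.

\begin{itemize}
\item If $n\le d$, then $D=kk'$. As $n\le t$, we have $\Phi=(n-t)(2d-n)-kk'\le0$.

\item If $k'\le d\le n$, then $D=kk'-(n-d)^2/2$. Using $t\ge d$ and $n\le2d$, we get
\[
\Phi\le(n-d)(2d-n)+(n-d)^2-kk'=d(n-d)-kk'=-(d-k)(d-k')\le0.
\]

\item If $k'\ge d$, then $D=kd-k^2/2$, and
\[
\Phi=(n-t)(2d-n)-k(2d-n)=(k'-t)(2d-n)\le0.
\]
\end{itemize}

This proves \eqref{eq:goal}. The proofs of Proposition~\ref{prop:inner} and Theorem~\ref{thm:main} are complete. \qed

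\section{Remarks}

\paragraph{The choice of ranks.}
If we take $e=\varepsilon t$ with $0\le\varepsilon\le1/4$, then each group of four colors contributes
\[
\big(2(1-\varepsilon)+4\varepsilon-8\varepsilon^2\big)t-O(1)=\Big(\frac{17}{8}-8\Big(\varepsilon-\frac18\Big)^2\Big)t-O(1)
\]
to $\log_2(|X||Y|)$. At $\varepsilon=0$ this equals the contribution $2t$ of four independent colors in \cite{Bra}. Thus, once two of the orders are reversed, imposing the linear relation costs nothing in the exponent. The relation then lets us move rank from the inner factor to the outer factor, where at first it is worth twice as much.

\paragraph{The inner factor is essentially optimal.}
Suppose that $M_1,\dots,M_4$ are any hollow matrices of rank at most $d$ with sum zero. Write $M_i(u,v)=\ip{a_u^i}{b_v^i}$ with vectors in $\F^d$. The concatenated vectors $a_u$ and $b_v$ span orthogonal subspaces of $\F^{4d}$, and one of these has dimension at most $2d$. So the index set splits into at most $2^{2d}$ classes, on each of which $a_u$ or $b_u$ is constant. Since the matrices are hollow, all four vanish on each class. With $m$ quadruples, a set $Y$ with no bad $t$-subset therefore has fewer than $t\,2^{2dm}$ elements. Proposition~\ref{prop:inner} attains $2^{(2d-O(1))m}$.

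\end{document}
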